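\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\eqdef{\mathrel{\overset{\text{def}}{=}}}
\newcommand\real{\mathbb{R}}
\newcommand\nat{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\ball{\mathbb{B}}
\newcommand\diff{\smallsetminus}
\newcommand\Prob{\mathrm{Prob}}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Compact Convex Sets without the\\ Simplicial Approximation Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The simplicial approximation property of Kalton, Peck and Roberts asks that all the simplices of a compact convex set can be pushed into a single finite-dimensional convex subset, by uniformly small continuous displacements. It is enough to make Schauder's proof of his fixed point theorem work without local convexity. We show that it can fail: for every $p \in {[0,1[}$, the space $L_p$ contains a compact convex set that does not have it. This disproves a statement that was published in 2003 on the basis of Cauty's first proof of Schauder's conjecture. Our set is not weakly admissible in the sense of Nhu either. The construction places the finitely supported probability measures of a compact space in $L_p$, as a totally bounded set, in such a way that measures close to a Dirac mass have a heavy cluster at each of a sequence of prescribed scales. The obstruction is a torsion class in the complex K-theory of an infinite cyclic covering.

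\medskip\noindent
MSC classification [2020]: 46A16, 52A07, 47H10, 54C55, 55N15
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Fixed point theorems on compact convex sets are usually proved by reduction to finite dimension. In a normed space, a partition of unity moves a compact convex set $Q$ slightly, into a polytope, and Brouwer's theorem does the rest. Juliusz Schauder \cite{Schauder} claimed the same conclusion in metric linear spaces, but the argument needs the convex hulls of small sets to be small. Whether the conclusion holds without local convexity became Problem~54 of the Scottish Book, and is known as Schauder's conjecture.

One does not need to move all of $Q$ at once. Nigel Kalton, N.~Tenney Peck and James W.~Roberts \cite{KPR} observed that the following \emph{simplicial approximation property} is enough: for every $\epsilon > 0$, there is a finite-dimensional compact convex subset of $Q$ into which every simplex of $Q$ can be moved, continuously and by less than $\epsilon$. This raises the question whether every compact convex set has the property. We show that the answer is no (Theorem~\ref{thm:main}):

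\begin{quote}
\emph{For every $p \in {]0,1[}$, there are a compact convex subset $Q$ of $L_p$ and a number $\epsilon > 0$ such that, for every $m \in \nat$, some simplex of $Q$ has no $\epsilon$-displacement in $Q$ whose image has dimension at most $m$.}
\end{quote}

The question has an unusual history. Roberts \cite{Roberts} built compact convex sets with no extreme points, which were natural candidates for counterexamples. Nguyen To Nhu and Le Hoang Tri \cite{NT} showed that the sets obtained by his method have the fixed point property, and Nhu \cite{Nhu} extended this to all \emph{weakly admissible} sets, a generalization of Victor Klee's admissible sets \cite{Klee}. Robert Cauty published a proof of Schauder's conjecture in 2001 \cite{Cauty01}. Tadeusz Dobrowolski \cite{Dob} gave a detailed version of it, and deduced that every compact convex set in a metric linear space has the simplicial approximation property. Cauty later reported an error in the proof of his Lemma~3, which he saw no reason to correct \cite[Section~1]{Cauty10}, since he had moved to a homological method \cite{Cauty05}. That method produces chain maps rather than continuous maps, and leaves the simplicial approximation property undecided. Our theorem shows that the statement in \cite{Dob} is false, so no repair of the 2001 argument can retain it. It does not decide Schauder's conjecture itself, which a recent survey lists as open \cite{DSZ}.

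The closest negative result is Cauty's metric linear space that is not an absolute retract \cite{Cauty94}. It rests on Alexander Dranishnikov's infinite-dimensional compactum of finite cohomological dimension \cite{Dran}. Among compact convex sets, we have the implications:
\begin{multline*}
  \text{absolute retract} \;\Rightarrow\; \text{admissible} \;\Rightarrow\; \text{weakly admissible} \\
  \;\Rightarrow\; \text{simplicial approximation property},
\end{multline*}
and it is the weakest of the four properties that we refute. The first two can be refuted by exhibiting one infinite-dimensional compactum that has no finite-dimensional approximation. Such a compactum says nothing about the last one, which only tests polyhedra. Each polyhedron can be approximated on its own, and what has to fail is uniformity over a sequence of them. Our polyhedra are contractible. Each carries a K-theory class that dies only after traveling a distance $n$ in an infinite cyclic covering, with $n$ tending to infinity, while a single approximating polytope would kill all these classes within a bounded distance.

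We borrow several techniques. The random functions of Section~\ref{sec:Lp} adapt Roberts' needle point construction \cite{Roberts,KPR}. They are combined with random partitions into balls of random radius, a standard tool in the theory of metric spaces (see e.g.\ \cite{CKR}). The use of J.~Frank Adams' self-map of a Moore space \cite{Adams} to keep K-theory alive along an inverse sequence is familiar from Joseph Taylor's example in shape theory \cite{Taylor}. Section~\ref{sec:cover} combines the cup-length argument of Lusternik--Schnirelmann theory with a classical type of nilpotence argument for finite groups (see \cite{Atiyah61,MNN}).

\paragraph{Outline.} Section~\ref{sec:prelim} fixes notation and lists the results that we quote. In Section~\ref{sec:Lp}, we place the finitely supported probability measures of an arbitrary compactum in $L_p$. Section~\ref{sec:cover} bounds the nilpotence of the classes that vanish on a finite covering. We apply it in Section~\ref{sec:negl} to \emph{negligible} maps, which carry our obstruction. In Section~\ref{sec:thin}, we build a particular compactum $Y$, and we show that every \emph{thin} complex over $Y$ gives rise to a negligible map. The two halves meet in Section~\ref{sec:main}, where an approximating polytope is turned into a thin complex.

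\section{Preliminaries}
\label{sec:prelim}

We fix $p \in {]0,1[}$. On a space $L_p(\Omega)$ we write $\|f\| \eqdef \int |f|^p$, so that $\|f+g\| \leq \|f\|+\|g\|$ and $\|tf\| = |t|^p \|f\|$. On a probability space, $\|f\| \leq (\E |f|)^p$. We write $L_p$ for $L_p([0,1])$.

A \emph{compactum} is a compact metrizable space, $\dim$ is covering dimension, and maps between topological spaces are continuous. A \emph{polytope} is the convex hull of a non-empty finite set, and a \emph{simplex} is the convex hull of a non-empty finite affinely independent set.

\begin{definition}[Simplicial approximation property]
\label{defn:sap}
Let $Q$ be a compact convex subset of a metric linear space. An \emph{$\epsilon$-displacement} of a subset $S$ of $Q$ is a map $\psi \colon S \to Q$ that moves every point by less than $\epsilon$. The set $Q$ has the \emph{simplicial approximation property} if, for every $\epsilon>0$, there is a finite-dimensional compact convex set $Q_\epsilon \subseteq Q$ such that every simplex $S \subseteq Q$ has an $\epsilon$-displacement with values in $Q_\epsilon$.
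\end{definition}

When the dimension of the domain is bounded, Schauder's argument does work.

\begin{lemma}
\label{lemma:approx}
Let $C$ be a non-empty, totally bounded convex subset of $L_p$, with closure $Q$. For all $m \in \nat$ and $\eta>0$, there is a polytope $\Pi \subseteq C$ such that, for every compactum $Z$ with $\dim Z \leq m$ and every map $f \colon Z \to Q$, there is a map $f' \colon Z \to \Pi$ with $\|f'(z)-f(z)\| < \eta$ for every $z$.
\end{lemma}
\begin{proof}
Cover $Q$ by finitely many open balls of radius $\eta/(m+1)$ with centers in $C$, and let $\Pi$ be the convex hull of the centers. The inverse images of the balls under $f$ have a finite open refinement $(O_\alpha)$ in which each point lies in at most $m+1$ sets. Let $(\varphi_\alpha)$ be a subordinate partition of unity, and let $x_\alpha$ be the center of a ball that contains $f[O_\alpha]$. We take $f' \eqdef \sum_\alpha \varphi_\alpha x_\alpha$. Then $f'(z)-f(z) = \sum_\alpha \varphi_\alpha(z)(x_\alpha - f(z))$ has at most $m+1$ non-zero terms, each of size less than $\eta/(m+1)$.
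\end{proof}

Simplicial complexes are finite, and are identified with their geometric realizations. The \emph{carrier} of a point is the smallest simplex that contains it. Every finite CW complex embeds in a Euclidean space as a retract of a neighborhood \cite[Corollary~A.10]{Hatcher}.

We refer to \cite{AtiyahK,Karoubi} for complex K-theory. For a locally compact space $U$, $K(U)$ is the group $K^0$ with compact supports. It is contravariant for proper maps, and every open embedding $j$ induces an extension by zero $j_!$. For a closed subset $A$ of a compactum $B$, we have $K(B,A) = K(B \diff A) = \widetilde K(B/A)$. The product of classes $a_i \in K(B,A_i)$ is always taken in $K(B,\bigcup_i A_i)$. Given a map $q \colon B' \to B$ of compacta, we say that $a \in K(B,A)$ \emph{vanishes on $B'$} if $q^*a = 0$ in $K(B',q^{-1}(A))$. Besides exact sequences and excision, we use the following.
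\begin{enumerate}
\item[(K1)] If $U$ is the union of an increasing sequence of open subsets $U_R$, then $K(U)$ is the direct limit of the groups $K(U_R)$.
\item[(K2)] (Bott periodicity.) For even $\ell$, the external product with a generator of $K(\real^\ell) \cong \Z$ is an isomorphism from $K(U)$ onto $K(U \times \real^\ell)$. External products commute with extension by zero.
\item[(K3)] (Gysin sequence.) Let $\xi$ be a complex line bundle over $B$. Every class in $K(B,A)$ that vanishes on the circle bundle of $\xi$ is of the form $(1-\xi)b$, with $b \in K(B,A)$.
\item[(K4)] (Transfer.) Let $q \colon B' \to B$ be an $r$-sheeted covering, and let $V$ be the direct image of the trivial line bundle, a vector bundle of rank $r$ over $B$. The transfer maps $q^*a$ to $aV$, for every $a \in K(B,A)$.
\item[(K5)] (Adams \cite[Theorem~1.7]{Adams}.) For suitable integers $m, r \geq 1$, there is a based map $\Sigma^{2r} M \to M$ that induces an isomorphism on $\widetilde K$, where $M$ is the Moore space $S^{2m-1} \cup_3 e^{2m}$.
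\end{enumerate}
Our finite coverings have a constant, non-zero number of sheets.

\section{Probability measures in $L_p$}
\label{sec:Lp}

In this section, $Y$ is any non-empty compactum, and $\Prob(Y)$ is the convex set of finitely supported probability measures on $Y$. Integrals against such measures are finite sums. For a pseudometric $d$ on $Y$, we let $\ball_d(y) \eqdef \{y' \in Y \mid d(y,y') \leq 1\}$.

\subsection{Random partitions}

\begin{lemma}
\label{lemma:partition}
For every continuous pseudometric $d$ on $Y$, there are an integer $s$ and a random function $a \colon Y \to \{1,\cdots,s\}$ such that, for all $y, y' \in Y$:
\begin{enumerate}
\item if $a(y)=a(y')$ then $d(y,y') \leq 1$;
\item $\Pr(a(y) \neq a(y')) \leq 4s\, d(y,y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pick $c_1,\ldots,c_s$ so that every point is within $1/4$ of some $c_j$. Draw $r$ uniformly from $[1/4,1/2]$, and let $a(y)$ be the least $j$ such that $d(y,c_j) \leq r$. Item~1 is clear. If $a(y) \neq a(y')$, then $r$ lies between $d(y,c_j)$ and $d(y',c_j)$ for some $j$. For each $j$, this has probability at most $4d(y,y')$.
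\end{proof}

\subsection{One scale}

The important point in the next proposition is that $A$ depends neither on $Y$ nor on $d$.

\begin{proposition}
\label{prop:one}
For every $\eta \in {]0,1[}$, there is a number $A = A(p,\eta) \geq 1$ with the following property. For every $Y$ and every continuous pseudometric $d$ on $Y$, there are a standard probability space $\Omega$, a map $W \colon Y \to L_1(\Omega)$ with $|W(y)| \leq A$ for every $y$, and a function $g_\mu \colon Y \to [0,1]$ for each $\mu \in \Prob(Y)$, such that:
\begin{enumerate}
\item $\| \int \psi \cdot (W - g_\mu) \,d\mu \| \leq \eta$ for every function $\psi \colon Y \to [-1,1]$;
\item $g_{\delta_y}(y) = 1$ for every $y \in Y$;
\item if $g_\mu(y) > 0$ then $\mu(\ball_d(y)) \geq 1/A$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an integer $m \geq 2$ such that $1/m + (3/\sqrt m)^p \leq \eta$. Let $t_0 \eqdef 1$. For $i=1,\ldots,m$ in turn, choose $\theta_i \in {]0,t_{i-1}[}$ with $\theta_i^{1-p} \leq t_{i-1}/m^2$, and let $t_i \eqdef \theta_i/m$. We let $A \eqdef 1/t_m$.

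Let $a_1,\ldots,a_m$ be copies of the random function of Lemma~\ref{lemma:partition}. For $i \leq m$ and $j \leq s$, let $b_{ij}$ be equal to $1$ with probability $\theta_i$, and to $0$ otherwise. We take all the $a_i$ and $b_{ij}$ independent, and we define:
\[
  W(y) \eqdef 1 - \frac 1 m \sum_{i=1}^m \frac {b_{i,a_i(y)}} {\theta_i}.
\]
Then $|W(y)| \leq A$. We have $W(y)=W(y')$ outside an event of probability at most $4ms\,d(y,y')$, so $W$ is continuous from $Y$ to $L_1(\Omega)$.

Let $\mu \in \Prob(Y)$. We write $\mu_{ij} \eqdef \mu(a_i^{-1}(j))$ and $\mu_i(y) \eqdef \mu_{i,a_i(y)}$. For fixed $y$, the law of $\mu_i(y)$ does not depend on $i$. We define:
\[
  g_\mu(y) \eqdef 1 - \frac 1 m \sum_{i=1}^m \Pr(\mu_i(y) < t_i).
\]

1. Let $c_{ij} \eqdef \int_{a_i^{-1}(j)} \psi\,d\mu$, so that $|c_{ij}| \leq \mu_{ij}$. We sort the indices $j$ according to the size of $\mu_{ij}$:
\begin{align*}
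  H_i & \eqdef \sum_{j \colon \mu_{ij} \geq t_{i-1}} c_{ij} \frac{b_{ij}}{\theta_i}, &
  I_i & \eqdef \sum_{j \colon t_i \leq \mu_{ij} < t_{i-1}} c_{ij} \frac{b_{ij}}{\theta_i}, \\
  J_i & \eqdef \sum_{j \colon \mu_{ij} < t_i} c_{ij} \Big(\frac{b_{ij}}{\theta_i} - 1\Big), &
  G_i & \eqdef \sum_{j \colon \mu_{ij} < t_i} c_{ij}.
\end{align*}
Since $\E G_i = \int \psi(y) \Pr(\mu_i(y)<t_i)\,d\mu(y)$, we have:
\[
  \int \psi \cdot (g_\mu - W)\,d\mu = \frac 1 m \sum_{i=1}^m (H_i + I_i + J_i + G_i - \E G_i).
\]
The first three estimates below are obtained by conditioning on $a_i$.
\begin{itemize}
\item The sum $H_i$ has at most $1/t_{i-1}$ terms, so $\|H_i\| \leq \theta_i^{1-p}/t_{i-1} \leq 1/m^2$.
\item We have $\E|I_i| \leq \int \Pr(t_i \leq \mu_i(y) < t_{i-1})\,d\mu(y)$. The intervals $[t_i,t_{i-1}[$ are disjoint and the law of $\mu_i(y)$ is independent of $i$, so $\sum_i \E|I_i| \leq 1$.
\item The terms of $J_i$ are conditionally independent and centered. Their variances add up to at most $\sum_{j \colon \mu_{ij}<t_i} \mu_{ij}^2/\theta_i \leq t_i/\theta_i = 1/m$, so $\E|J_i| \leq 1/\sqrt m$.
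\item The variables $G_i$ are independent and bounded by $1$, so $\E|\frac 1 m \sum_i (G_i - \E G_i)| \leq 1/\sqrt m$.
\end{itemize}
Hence $\|\int \psi \cdot (g_\mu - W)\,d\mu\| \leq 1/m + (3/\sqrt m)^p \leq \eta$.

2. If $\mu=\delta_y$, then $\mu_i(y)=1$ for every $i$.

3. If $g_\mu(y)>0$, then for some $i$ we have $\mu_i(y) \geq t_i \geq 1/A$ with positive probability. Moreover, $a_i^{-1}(a_i(y))$ is included in $\ball_d(y)$.
\end{proof}

\subsection{All scales}

\begin{theorem}
\label{thm:embed}
There are integers $k_n \geq n$, $n \geq 1$, depending only on $p$, with the following property. For every non-empty compactum $Y$, every compatible metric $d_0$ on $Y$ and every sequence $d_1, d_2, \ldots$ of continuous pseudometrics on $Y$, there are an injective affine function $\Phi \colon \Prob(Y) \to L_p$ and a number $\epsilon_0>0$ such that:
\begin{enumerate}
\item the image of $\Phi$ is totally bounded, and $y \mapsto \Phi(\delta_y)$ is continuous;
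\item if $\|\Phi(\mu) - \Phi(\delta_y)\| < \epsilon_0$, then the support of $\mu$ contains a point $y'$ such that $d_0(y,y')<1$ and $\mu(\ball_{d_n}(y')) > 1/k_n$ for every $n \geq 1$.
\end{enumerate}
\end{theorem}
\begin{proof}
We define $\eta_n \eqdef 8^{-n}(A_1 \cdots A_{n-1})^{-p}$ and $A_n \eqdef A(p,\eta_n)$ by induction on $n \geq 1$, and we pick an integer $k_n > \max(n,A_n)$. Proposition~\ref{prop:one}, applied to $\eta_n$ and $d_n$, provides $\Omega_n$, $W_n$ and $g_{n,\mu}$. We work on $\Omega \eqdef \prod_n \Omega_n$, and we let $V_n(y) \eqdef W_1(y) \cdots W_n(y)$, with $V_0(y) \eqdef 1$. Each $V_n$ is continuous from $Y$ to $L_1(\Omega)$, since its factors are continuous and uniformly bounded.

Let $g \colon Y \to [0,1]$ be any function. We fix the first $n-1$ coordinates of $\Omega$, apply item~1 of Proposition~\ref{prop:one} to $\psi \eqdef V_{n-1}\, g/(A_1 \cdots A_{n-1})$, and integrate over those coordinates. This gives:
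\begin{equation}
\label{eq:step}
  \Big\| \int V_n\, g \,d\mu - \int V_{n-1}\, g_{n,\mu}\, g \,d\mu \Big\| \leq 8^{-n}.
\end{equation}
For $\mu=\delta_y$ and $g=1$, this reads $\|V_n(y)-V_{n-1}(y)\| \leq 8^{-n}$. Hence $V_n$ converges uniformly to a map $V \colon Y \to L_p(\Omega)$.

Let $w_{N,\mu} \eqdef \prod_{n>N} g_{n,\mu}$, a function from $Y$ to $[0,1]$. We add up the inequalities (\ref{eq:step}) for $N < n \leq N'$, with $g \eqdef g_{n+1,\mu} \cdots g_{N',\mu}$, and we let $N'$ tend to infinity:
\begin{equation}
\label{eq:tail}
  \Big\| \int V \,d\mu - \int V_N\, w_{N,\mu} \,d\mu \Big\| \leq \frac {8^{-N}} 7 \qquad (N \geq 0).
\end{equation}

Let $(\varphi_i)_{i \geq 1}$ be a dense sequence in the unit ball of $C(Y)$, and give $\nat^* \eqdef \{1,2,\cdots\}$ the measure with weights $2^{-i}$. The formula $J(\mu) \eqdef (\int \varphi_i\,d\mu)_{i \geq 1}$ defines an injective affine map from the compactum of all Borel probability measures on $Y$, with the weak topology, to $L_p(\nat^*)$. We let:
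\[
  \Phi(\mu) \eqdef \Big(\int V\,d\mu,\; J(\mu)\Big) \in L_p(\Omega \sqcup \nat^*),
\]
and we embed the latter space linearly and isometrically in $L_p$. Then $\Phi$ is affine and injective.

1. Continuity is clear, and the image of $J$ is compact. For fixed $N$, the functions $\int V_N w_{N,\mu}\,d\mu$ lie in the convex hull of the compact subset $\{0\} \cup V_N[Y]$ of the Banach space $L_1(\Omega)$. They therefore form a totally bounded set in $L_1(\Omega)$, hence in $L_p(\Omega)$. By (\ref{eq:tail}), the functions $\int V\,d\mu$ form a totally bounded set, too.

2. The pairs $(\mu,y)$, with $\mu$ a Borel probability measure such that $\int \min(1,d_0(y,\cdot))\,d\mu \geq 1/2$, form a compact set on which $J(\mu) \neq J(\delta_y)$. Hence there is an $\epsilon_0 \in {]0,1/7]}$ such that $\|J(\mu)-J(\delta_y)\| < \epsilon_0$ implies $\mu(\{y' \mid d_0(y,y')<1\}) > 1/2$.

Now let $\|\Phi(\mu)-\Phi(\delta_y)\| < \epsilon_0$. We use (\ref{eq:tail}) with $N=0$, both for $\mu$ and for $\delta_y$. Since $w_{0,\delta_y}(y)=1$, we obtain $|1 - \int w_{0,\mu}\,d\mu|^p < 3/7$. Therefore $\mu(\{y' \mid w_{0,\mu}(y')>0\}) > 1/2$. It follows that some $y'$ in the support of $\mu$ satisfies both $d_0(y,y')<1$ and $w_{0,\mu}(y')>0$. For every $n \geq 1$ we then have $g_{n,\mu}(y')>0$, so $\mu(\ball_{d_n}(y')) \geq 1/A_n > 1/k_n$.
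\end{proof}

The integers $k_n$ are fixed for the rest of the paper. We will build $Y$ from them.

\section{Finite coverings}
\label{sec:cover}

In this section, $B$ is a compactum, and $A$, $A_i$ are closed subsets of $B$.

\begin{lemma}
\label{lemma:LS}
Let $B$ be the union of closed subsets $B_1,\ldots,B_T$. If $a_i \in K(B,A_i)$ vanishes on $B_i$ for each $i$, then $a_1 \cdots a_T = 0$.
\end{lemma}
\begin{proof}
By excision, $K(A_i \cup B_i, A_i) \cong K(B_i, A_i \cap B_i)$. The exact sequence of the triple $(B, A_i \cup B_i, A_i)$ then shows that $a_i$ comes from $K(B, A_i \cup B_i)$. The product of these lifts lies in $K(B,B)=0$.
\end{proof}

\begin{lemma}
\label{lemma:cyclic}
Let $B' \to B$ be a principal $\Z/3$-bundle. If seven classes $a_i \in K(B,A_i)$ satisfy $3a_i=0$ and vanish on $B'$, then $a_1 \cdots a_7=0$.
\end{lemma}
\begin{proof}
Let $\xi \eqdef B' \times_{\Z/3} \mathbb C$. Its circle bundle $S = B' \times_{\Z/3} S^1$ is the union of the images of $B' \times \{e^{it} \mid 0 \leq t \leq \pi/3\}$ and of $B' \times \{e^{it} \mid \pi/3 \leq t \leq 2\pi/3\}$. Each of these two closed sets is homeomorphic to $B' \times [0,1]$ over $B$, so every $a_i$ vanishes on both. By Lemma~\ref{lemma:LS}, the classes $a_1a_2$, $a_3a_4$ and $a_5a_6$ vanish on $S$. By (K3), $a_1 \cdots a_6 = (1-\xi)^3 b$ for some $b \in K(B, A_1 \cup \cdots \cup A_6)$. Since $\xi^3=1$, we have $(1-\xi)^3 = 3(\xi^2-\xi)$. We conclude because $3a_7=0$.
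\end{proof}

\begin{proposition}
\label{prop:nil}
Let $B$ be the union of closed subsets $B_1,\ldots,B_T$, and let $B'_\tau \to B_\tau$ be a covering with at most $k$ sheets, for each $\tau$. Let $\ell \geq T\, 7^k$. If $\ell$ classes $a_i \in K(B,A_i)$ satisfy $3a_i=0$ and vanish on every $B'_\tau$, then $a_1 \cdots a_\ell = 0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:LS}, it is enough to deal with $T=1$, namely with a covering $B' \to B$ with $j \leq k$ sheets. Let $B'' \to B$ be the associated principal bundle under the symmetric group $\mathfrak S_j$. It factors through $B'$, so every $a_i$ vanishes on $B''$.

Let $H$ be a Sylow $3$-subgroup of $\mathfrak S_j$. Its order is $3^s$ with $s \leq k$, and there is a chain $1=H_0 \lhd H_1 \lhd \cdots \lhd H_s=H$ with quotients $\Z/3$. Each map $B''/H_r \to B''/H_{r+1}$ is a principal $\Z/3$-bundle. By Lemma~\ref{lemma:cyclic} and induction on $r$, every product of $7^r$ of the classes $a_i$ vanishes on $B''/H_r$. In particular, $a \eqdef a_1 \cdots a_\ell$ vanishes on $B''/H$.

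The number $n$ of sheets of $B''/H \to B$ is prime to $3$. By (K4), $aV=0$ for some vector bundle $V$ of rank $n$. Since $V$ is locally trivial, Lemma~\ref{lemma:LS} shows that $(V-n)^N=0$ for some $N$. Hence $n^N a = (n-V)^N a = 0$. Together with $3a=0$, this implies $a=0$.
\end{proof}

\section{Negligible maps}
\label{sec:negl}

\subsection{A multiplication on a Moore space}

\begin{lemma}
\label{lemma:moore}
There are a connected, based finite CW complex $M'$, with reduced suspension $M$, a class $\gamma \in \widetilde K(M)$, and a based map $x \wedge x' \mapsto x \odot x'$ from $M \wedge M$ to $M$ such that:
\begin{enumerate}
\item $3\gamma=0$;
\item the pullback of $\gamma$ along $\odot$ is $\pm \gamma \times \gamma$;
\item for every $N \geq 1$, the external power $\gamma^{\times N}$ is non-zero in $\widetilde K(M^{\wedge N})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start from (K5). Suspending an even number of times, we may assume that $m \geq 2$ and that $r$ divides $m$. Then $M$ is the suspension of $M' \eqdef S^{2m-2} \cup_3 e^{2m-1}$. Composing $m/r$ suspensions of Adams' map, we obtain a map $\alpha \colon M \wedge S^{2m} \to M$ that is an isomorphism on $\widetilde K$. Let $\kappa \colon M \to S^{2m}$ collapse the bottom cell, and let $\beta$ generate $\widetilde K(S^{2m})$. We define $\gamma \eqdef \kappa^*\beta$ and $x \odot x' \eqdef \alpha(x \wedge \kappa(x'))$.

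1 and 2. The class $\gamma$ generates $\widetilde K(M) \cong \Z/3$, and $\gamma \times \beta$ generates $\widetilde K(M \wedge S^{2m}) \cong \Z/3$. Hence $\alpha^*\gamma = \pm \gamma \times \beta$.

3. Let $a \in \widetilde K(M^{\wedge N})$. We smash $M^{\wedge N}$ with the cofiber sequence $M \to S^{2m} \to S^{2m}$, whose second map has degree $\pm 3$. The resulting exact sequence and (K2) show that $a \times \gamma=0$ if and only if $a \in 3\widetilde K(M^{\wedge N})$. The identity map of $M$ has stable order $3$, because the first stable stem has no $3$-torsion. Therefore $3\widetilde K(M^{\wedge N})=0$, and item~3 follows by induction on $N$.
\end{proof}

We write $*$ for the base point of $M$, and we let:
\[
  X \eqdef \{(\theta,x) \in \real/\Z \times M \mid \theta=0 \text{ or } x=*\}.
\]
This is the wedge of a circle and of $M$. We equip it with the continuous product $(\theta,x)(\theta',x') \eqdef (\theta+\theta', x \odot x')$. The result is in $X$: if $x \odot x' \neq *$, then $x \neq *$ and $x' \neq *$, so $\theta=\theta'=0$. No associativity is claimed, and products of several factors are bracketed from the left unless stated otherwise.

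\subsection{The obstruction}

Let $Z$ be a compactum, and let $u=(\theta,f)$ be a map from $Z$ to $X$. We form the infinite cyclic covering
\[
  Z_u \eqdef \{(z,t) \in Z \times \real \mid t+\Z = \theta(z)\},
\]
and we define $\widehat u \colon Z_u \to M$ by $\widehat u(z,t) \eqdef f(z)$ if $t=0$, and $\widehat u(z,t) \eqdef *$ otherwise. By definition of $X$, we have $\widehat u(z,t)=f(z)$ on the whole open set where $|t|<1$, so $\widehat u$ is continuous. It equals $*$ outside a compact set, and therefore defines a class $\gamma(u) \eqdef \widehat u^*\gamma$ in $K(Z_u)$.

For an integer $R \geq 1$, let $Z_u^R$ be the compact subset of $Z_u$ where $|t| \leq R$, and $\partial Z_u^R$ be the subset where $|t|=R$. We also have a class $\gamma_R(u) \eqdef \widehat u^*\gamma$ in $K(Z_u^R,\partial Z_u^R) = K(\{(z,t) \in Z_u \mid |t|<R\})$.

\begin{definition}[Negligible]
\label{defn:negl}
The map $u \colon Z \to X$ is \emph{negligible} if $\gamma(u)=0$. It is \emph{$R$-negligible} if $\gamma_R(u)=0$.
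\end{definition}

\begin{lemma}
\label{lemma:negl}
The following hold.
\begin{enumerate}
\item A map is negligible if and only if it is $R$-negligible for some $R$, if and only if it is $R$-negligible for every large enough $R$.
\item If $u$ is $R$-negligible, then so is $u \circ v$, for every map $v \colon Z' \to Z$ of compacta.
\item A map that is homotopic to a negligible map is negligible. In particular, null-homotopic maps are negligible.
\item If $Z$ is a finite disjoint union of closed subsets on each of which $u$ is negligible, then $u$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Extension by zero sends $\gamma_R(u)$ to $\gamma_{R+1}(u)$ and to $\gamma(u)$. We conclude by (K1).

2. The class $\gamma_R(u \circ v)$ is the pullback of $\gamma_R(u)$ along $(z',t) \mapsto (v(z'),t)$.

3. Let $U$ be a homotopy from $u_0$ to $u_1$. By path lifting, the inclusions of $Z_{u_0}$ and of $Z_{u_1}$ in $(Z \times [0,1])_U$ are proper homotopy equivalences. They pull $\gamma(U)$ back to $\gamma(u_0)$ and to $\gamma(u_1)$. Finally, $X$ is path-connected, and $\widehat u$ is constant when $u$ is the constant map $(0,*)$.

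4. The group $K(Z_u)$ splits as the corresponding direct sum.
\end{proof}

The bound $R$ is preserved in item~2, but need not be in item~3. This difference is what we will exploit.

\begin{proposition}
\label{prop:product}
Let $Z$ be a compactum that is the union of closed subsets $Z_1,\ldots,Z_T$, and let $q_\tau \colon Z'_\tau \to Z_\tau$ be coverings with at most $k$ sheets. Let $\ell \geq T\,7^k$ be even, and let $u_1,\ldots,u_\ell$ be maps from $Z$ to $X$. If every $u_i \circ q_\tau$ is negligible, then the pointwise product $u \eqdef u_1 \cdots u_\ell$ is negligible.
\end{proposition}
\begin{proof}
We write $u_i=(\theta_i,f_i)$, and we choose $R$ so that every $u_i \circ q_\tau$ is $R$-negligible. Let:
\[
  B \eqdef \{(z,t) \in Z \times [-R,R]^\ell \mid t_i+\Z=\theta_i(z) \text{ for every } i\}.
\]
Let $A_i$ be the subset of $B$ where $|t_i|=R$, and $B^\circ \eqdef B \diff \bigcup_i A_i$. Let $a_i \in K(B,A_i)$ be the pullback of $\gamma_R(u_i)$ along $(z,t) \mapsto (z,t_i)$. We have $3a_i=0$.

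Let $B_\tau$ be the part of $B$ that lies over $Z_\tau$, and $B'_\tau \eqdef B_\tau \times_{Z_\tau} Z'_\tau$. This is a covering of $B_\tau$ with at most $k$ sheets. The pullback of $a_i$ to $B'_\tau$ is a pullback of $\gamma_R(u_i \circ q_\tau)$, hence is zero. By Proposition~\ref{prop:nil}, $a_1 \cdots a_\ell=0$ in $K(B^\circ)$.

We must transport this equality to $Z_u$. Let $O$ be the open set of points $z \in Z$ such that $f_i(z) \neq *$ for every $i$. The map $f \eqdef f_1 \odot \cdots \odot f_\ell$ sends $Z \diff O$ to $*$, so it defines a class $c \eqdef f^*\gamma \in K(O)$. Every $\theta_i$ is zero on $O$. Hence we have open embeddings $j \colon O \to B^\circ$ and $j' \colon O \to Z_u$, given by $j(z) \eqdef (z,0,\cdots,0)$ and $j'(z) \eqdef (z,0)$.

The map $\widehat u$ is equal to $f$ on $j'[O]$ and to $*$ elsewhere, so $\gamma(u)=j'_!c$. Similarly, the map $(z,t) \mapsto \widehat u_1(z,t_1) \odot \cdots \odot \widehat u_\ell(z,t_\ell)$ on $B$ is equal to $f$ on $j[O]$ and to $*$ elsewhere. By Lemma~\ref{lemma:moore}, item~2, $j_!c = \pm a_1 \cdots a_\ell = 0$.

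Let $I \eqdef {]-1/2,1/2[}^\ell$, let $\iota \colon I \to \real^\ell$ be the inclusion, and let us define:
\[
  e \colon B^\circ \times I \to Z_u \times \real^\ell, \qquad
  e(z,t,s) \eqdef \Big(z, \sum_i t_i,\; t+s\Big).
\]
This map is injective, because $t_i$ is the only element of $\theta_i(z)$ at distance less than $1/2$ from $t_i+s_i$. It is a local homeomorphism, because $B^\circ \to Z$ and $Z_u \to Z$ are. Hence $e$ is an open embedding, and $e \circ (j \times \mathrm{id}) = j' \times \iota$. Given a generator $\beta$ of $K(I)$, we obtain:
\[
  \gamma(u) \times \iota_!\beta = (j' \times \iota)_!(c \times \beta) = e_!(j_!c \times \beta) = 0.
\]
Since $\iota_!\beta$ generates $K(\real^\ell)$, (K2) implies that $\gamma(u)=0$.
\end{proof}

\subsection{Long cones}

Let $D$ be the cone $(M' \times [0,2])/(M' \times \{0\})$, with base $\partial D \eqdef M' \times \{2\}$. Writing $M$ as $M' \wedge ([0,1]/\{0,1\})$, we define, for every $n \geq 1$:
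\[
  \sigma([x,s]) \eqdef x \wedge \min(s,1), \qquad
  h_n([x,s]) \eqdef n \max(s-1,0), \qquad
  \chi_n \eqdef (h_n+\Z, \sigma).
\]
If $\sigma(z) \neq *$ then $h_n(z)=0$, so $\chi_n$ maps $D$ to $X$. The inner half of the cone covers $M$, and the outer half then winds $n$ times around the circle. The map $\sigma$ induces a homotopy equivalence from $D/\partial D$ to $M$.

We say that $u_1 \colon Z \to X$ is \emph{near} $u_0 \colon Z \to X$ if there is a homotopy $u_s=(\theta_s,f_s)$ between them such that $\theta_s(z) \neq \theta_0(z)+1/2$ for all $s$ and $z$.

\begin{proposition}
\label{prop:cone}
Let $N \geq 1$ and $n>R \geq 1$ be integers. Let $w \colon D^N \to X$ map $(z_1,\cdots,z_N)$ to the product of $\chi_n(z_1),\ldots,\chi_n(z_N)$, with any fixed bracketing. No map near $w$ is $R$-negligible.
\end{proposition}
\begin{proof}
We have $w=(h+\Z,f)$, where $h(z) \eqdef \sum_i h_n(z_i)$ and $f(z)$ is the $\odot$-product of the points $\sigma(z_i)$. Let $\partial$ be the set of points of $D^N$ with some coordinate in $\partial D$. Then $h \geq n$ on $\partial$, and $f(z) \neq *$ implies $h(z)=0$. Since $D^N/\partial=(D/\partial D)^{\wedge N}$, items~2 and~3 of Lemma~\ref{lemma:moore} show that $f^*\gamma \neq 0$ in $K(D^N,\partial)$.

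Let $(u_s)$ be a homotopy witnessing that $u_1$ is near $u_0=w$. Its first component lifts to a homotopy $H_s \colon D^N \to \real$ with $H_0=h$, and $|H_s-h|<1/2$. In particular, $H_s>R$ on $\partial$. Hence $F_s(z) \eqdef \widehat u_s(z,H_s(z))$ defines a homotopy of maps from $(D^N,\partial)$ to $(M,*)$. As $F_0=f$, we obtain that $F_1^*\gamma \neq 0$ in $K(D^N,\partial)$.

Let $U \eqdef \{z \in D^N \mid |H_1(z)|<R\}$, an open set disjoint from $\partial$. The map $z \mapsto (z,H_1(z))$ is proper from $U$ to the subset of $(D^N)_{u_1}$ where $|t|<R$. It pulls $\gamma_R(u_1)$ back to a class of $K(U)$ whose extension by zero to $D^N \diff \partial$ is $F_1^*\gamma$. Therefore $\gamma_R(u_1) \neq 0$.
\end{proof}

\section{Thin complexes}
\label{sec:thin}

\subsection{Clusters}

\begin{definition}[Labeled complex]
\label{defn:thin}
A \emph{labeled complex} over a set $Y$ is a simplicial complex $F$ in which each vertex $v$ has a label $\lambda(v) \in Y$. Given a pseudometric $d$ on $Y$ and an integer $k \geq 1$, $F$ is \emph{$(d,k)$-thin} if no simplex has $k+1$ vertices whose labels are pairwise at distance more than $2$.
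\end{definition}

The vertices of each simplex of a thin complex fall into at most $k$ clusters. The next lemma organizes these clusters into a bounded number of finite coverings.

\begin{lemma}
\label{lemma:cluster}
Let $F$ be a $(d,k)$-thin labeled complex. Then $F$ is the union of $k^2$ closed subsets $F_\tau$, possibly empty, such that for each $\tau$ there are a covering $q_\tau \colon F'_\tau \to F_\tau$ with at most $k$ sheets, a labeled complex $G_\tau$, and maps $v_\tau \colon F'_\tau \to G_\tau$ and $g_\tau \colon G_\tau \to F$ with the following properties.
\begin{enumerate}
\item The set of labels of each simplex of $G_\tau$ has diameter at most $4^k$, and is included in the set of labels of some simplex of $F$.
\item For every $z \in G_\tau$, some vertex of the carrier of $z$ has the same label as some vertex of the carrier of $g_\tau(z)$.
\item The maps $q_\tau$ and $g_\tau \circ v_\tau$ are homotopic as maps to $F$.
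\end{enumerate}
\end{lemma}
\begin{proof}
We see a simplex $s$ as a non-empty set of vertices, and we measure distances between vertices through their labels. Let $n_j(s)$ be the largest number of vertices of $s$ that are pairwise at distance more than $2 \cdot 4^j$. Then $k \geq n_0(s) \geq \cdots \geq n_k(s) \geq 1$, so there is a least $j \in \{1,\cdots,k\}$ such that $n_{j-1}(s)=n_j(s)$. Let $m$ be this common value. We call $(j,m) \in \{1,\cdots,k\}^2$ the \emph{type} of $s$.

Choose $m$ vertices of $s$ that are pairwise at distance more than $2 \cdot 4^j$. Every vertex of $s$ is within $2 \cdot 4^{j-1}$ of one of them, since $n_{j-1}(s)=m$. Two vertices that are close to the same chosen vertex are at distance at most $4^j$. Two vertices that are close to different ones are at distance more than $4^j$. Hence ``being at distance at most $4^j$'' is an equivalence relation on $s$, with exactly $m$ classes, which we call the \emph{clusters} of $s$. If $s \subseteq s'$ have the same type, inclusion induces an injection, and therefore a bijection, from the clusters of $s$ to those of $s'$.

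Let us fix a type $\tau=(j,m)$. Let $E_\tau$ be the full subcomplex of the barycentric subdivision of $F$ spanned by the barycenters of the simplices of type $\tau$. The vertices of $G_\tau$ are the pairs $(s,c)$, where $s$ has type $\tau$ and $c$ is a cluster of $s$. Its simplices are the chains for componentwise inclusion. We give $(s,c)$ the label of an arbitrary vertex of $c$. The simplicial map $g_\tau \colon G_\tau \to E_\tau \subseteq F$ sends $(s,c)$ to the barycenter of $s$. By the bijections above, it is an $m$-sheeted covering of $E_\tau$.

1 and 2. Consider a chain $(s_0,c_0) < \cdots < (s_i,c_i)$. All its labels are labels of vertices of $c_i$, which proves item~1. If this chain is the carrier of $z$, then $s_i$ is the carrier of $g_\tau(z)$ in $F$, which proves item~2.

3. Let $F_\tau$ be the set of points whose coordinates on the vertices of $E_\tau$, in the barycentric subdivision, add up to at least $1/k^2$. These closed sets cover $F$. Dropping the other coordinates and renormalizing defines a retraction from $F_\tau$ onto $E_\tau$, which is homotopic to the inclusion of $F_\tau$ in $F$ along straight lines. We let $F'_\tau$ be the pullback of $G_\tau \to E_\tau$ along this retraction, with projections $q_\tau$ and $v_\tau$.
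\end{proof}

\subsection{The compactum $Y$}
\label{sec:Y}

With the integers $k_n$ of Theorem~\ref{thm:embed}, we let, for $n \geq 1$:
\[
  \ell_n \eqdef 2\, k_{n+1}^2\, 7^{k_{n+1}}, \qquad
  N_n \eqdef \ell_1 \cdots \ell_n, \qquad
  X_n \eqdef X^{N_n}, \qquad
  P_n \eqdef D^{N_n}.
\]
We also let $Y_0 \eqdef X_0 \eqdef X$, and $Y_n \eqdef X_n \sqcup P_1 \sqcup \cdots \sqcup P_{n-1}$ for $n \geq 1$. These are finite CW complexes, and each $P_n$ is contractible. We define $b_n \colon Y_n \to Y_{n-1}$ as follows.
\begin{itemize}
\item On $X_n$, it multiplies the coordinates in consecutive blocks of length $\ell_n$, and takes its values in $X_{n-1}$.
\item On $P_{n-1}$, if $n \geq 2$, it applies $\chi_{n-1}$ to each coordinate, and takes its values in $X_{n-1}$.
\item On the remaining summands, it is the identity.
\end{itemize}
Let $Y$ be the inverse limit, a non-empty compactum with projections $\pi_n \colon Y \to Y_n$. There is a map $i_n \colon P_n \to Y$ determined by $\pi_j(i_n(z))=z$ for every $j>n$. The composite $w_n \eqdef \pi_0 \circ i_n \colon P_n \to X$ is a map of the kind considered in Proposition~\ref{prop:cone}, with $N=N_n$.

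We now choose compatible metrics $\varrho_n$ on the spaces $Y_n$ such that:
\begin{enumerate}
\item[(a)] any two maps from a compactum to $Y_n$ at uniform distance at most $2$ are homotopic, and are near each other if $n=0$;
\item[(b)] $\varrho_{n-1}(b_n(x),b_n(x')) \leq \varrho_n(x,x')/2$ for all $n \geq 1$ and $x,x' \in Y_n$.
\end{enumerate}
To this end, we embed $Y_n$ in a Euclidean space as a retract of a neighborhood. Retracting straight-line homotopies shows that (a) holds for a large multiple of the Euclidean metric. Adding $2\varrho_{n-1}(b_n(x),b_n(x'))$ to that metric, by induction on $n$, ensures (b). For $y,y' \in Y$, we abbreviate $\varrho_n(\pi_n(y),\pi_n(y'))$ as $\varrho_n(y,y')$.

An \emph{$n$-realization} of a labeled complex $F$ over $Y$ is a map $u \colon F \to Y_n$ such that $\varrho_n(u(z),\pi_n(\lambda(v))) \leq 1$ whenever $v$ is a vertex of the carrier of $z$. There are numbers $r_n \in {]0,1]}$ such that:
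\begin{enumerate}
\item[(c)] every labeled complex in which the labels of each simplex have $\varrho_n$-diameter at most $r_n$ has an $n$-realization.
\end{enumerate}
Indeed, we extend $\pi_n \circ \lambda$ affinely over each simplex, in the ambient Euclidean space, and we retract onto $Y_n$. Taking convex hulls does not increase Euclidean diameters, so $r_n$ can be chosen independently of the complex.

Finally, we let $d_n \eqdef 4^{k_n} \varrho_n/r_n$ on $Y$, for $n \geq 1$, and we choose a compatible metric $d_0$ on $Y$ such that $d_0 \geq 4\varrho_1/r_1$. We call a labeled complex over $Y$ \emph{thin} if it is $(d_n,k_n)$-thin for every $n \geq 1$.

\subsection{Realizations of thin complexes}

We call a map $u \colon Z \to Y_n$ \emph{negligible} if each coordinate of its restriction $u^{-1}(X_n) \to X_n$ is negligible. For $n=0$, this is Definition~\ref{defn:negl}. Since $X_n$ is open and closed in $Y_n$, Lemma~\ref{lemma:negl} shows that this notion is preserved by homotopies and by precomposition, and that locally constant maps are negligible.

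\begin{theorem}
\label{thm:descent}
For every thin labeled complex $F$ over $Y$, every $n \geq 1$ and every $n$-realization $u$ of $F$, the map $b_n \circ u \colon F \to Y_{n-1}$ is negligible.
\end{theorem}
\begin{proof}
We fix a finite subset $\Lambda$ of $Y$, and we prove the claim for all thin complexes with labels in $\Lambda$, by downward induction on $n$.

By (b), for every large enough $n$, distinct points of $\Lambda$ are at $\varrho_n$-distance more than $2$. If such a complex has an $n$-realization $u$, then the two ends of each edge have the same label, as one sees by evaluating $u$ at the midpoint. Hence $u$ is within distance $1$ of a locally constant map. By (a), $b_n \circ u$ is homotopic to a locally constant map, and is therefore negligible.

We now assume the claim for $n+1$, and we consider an $n$-realization $u$ of $F$. We apply Lemma~\ref{lemma:cluster} with $d \eqdef d_{n+1}$ and $k \eqdef k_{n+1}$. By item~1 of that lemma, each $G_\tau$ is thin, has its labels in $\Lambda$, and the labels of each of its simplices have $\varrho_{n+1}$-diameter at most $r_{n+1}$. By (c), $G_\tau$ has an $(n+1)$-realization $u_\tau$. By the induction hypothesis, $b_{n+1} \circ u_\tau$ is negligible.

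Let $z \in G_\tau$, and let $y$ be the common label given by item~2 of the lemma. The point $u(g_\tau(z))$ is within distance $1$ of $\pi_n(y)$. By (b), $b_{n+1}(u_\tau(z))$ is within distance $1/2$ of $\pi_n(y)$. By (a), $u \circ g_\tau$ is homotopic to $b_{n+1} \circ u_\tau$, hence is negligible. By item~3 of the lemma, $u \circ q_\tau$ is negligible, for every $\tau$.

The set $(b_n \circ u)^{-1}(X_{n-1})$ is the disjoint union of $Z \eqdef u^{-1}(X_n)$ and, if $n \geq 2$, of $u^{-1}(P_{n-1})$. On the second set, $b_n \circ u$ factors through the contractible space $P_{n-1}$, so its coordinates are negligible. On $Z$, each coordinate of $b_n \circ u$ is a product of $\ell_n$ coordinates of $u$. These become negligible on the coverings $q_\tau^{-1}(Z \cap F_\tau)$ of the $k^2$ closed sets $Z \cap F_\tau$. Since $\ell_n$ is even and at least $k^2 7^k$, Proposition~\ref{prop:product} shows that the product is negligible.
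\end{proof}

\section{The counterexample}
\label{sec:main}

\subsection{Failure of simplicial approximation}

\begin{theorem}
\label{thm:main}
For every $p \in {]0,1[}$, there are a compact convex subset $Q$ of $L_p$ and a number $\epsilon>0$ with the following property. For every $m \in \nat$, there is a simplex $S \subseteq Q$ such that $\dim \psi[S] > m$ for every $\epsilon$-displacement $\psi \colon S \to Q$. In particular, $Q$ does not have the simplicial approximation property.
\end{theorem}
\begin{proof}
We apply Theorem~\ref{thm:embed} to the compactum $Y$ and to the distances $d_0,d_1,\ldots$ of Section~\ref{sec:Y}. We identify $\Prob(Y)$ with its image $C$ under $\Phi$. Let $Q$ be the closure of $C$, a compact convex set, and let $\epsilon \eqdef \epsilon_0/8$. Note that item~2 of Theorem~\ref{thm:embed}, applied to a Dirac measure, gives:
\begin{equation}
\label{eq:dirac}
  \|\delta_y-\delta_{y'}\| < \epsilon_0 \text{ implies } d_0(y,y')<1.
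\end{equation}

Let us assume that, for some $m$, every simplex of $Q$ has an $\epsilon$-displacement whose image has dimension at most $m$. Let $\Pi \subseteq C$ be the polytope that Lemma~\ref{lemma:approx} provides for $m$ and $\eta \eqdef \epsilon$, and let $e$ be its dimension. The set
\[
  \Pi_0 \eqdef \{\mu \in \Pi \mid \|\mu-\delta_y\| \leq 3\epsilon \text{ for some } y \in Y\}
\]
is compact, since $y \mapsto \delta_y$ is continuous.

\emph{A thin complex.} For each $\mu \in \Pi_0$, we choose $y_\mu \in Y$ with $\|\mu-\delta_{y_\mu}\| \leq 3\epsilon$. Theorem~\ref{thm:embed} gives a point $y'_\mu$ such that $d_0(y_\mu,y'_\mu)<1$ and $\mu(\ball_{d_n}(y'_\mu))>1/k_n$ for every $n \geq 1$. Affine functions are continuous on the polytope $\Pi$, so
\[
  U_\mu \eqdef \{\nu \in \Pi_0 \mid \|\nu-\mu\|<\epsilon \text{ and } \nu(\ball_{d_n}(y'_\mu))>1/k_n \text{ for } 1 \leq n \leq e\}
\]
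is an open neighborhood of $\mu$ in $\Pi_0$. We choose a finite open cover $(O_\alpha)$ of $\Pi_0$, with $O_\alpha \subseteq U_{\mu_\alpha}$, in which each point lies in at most $e+1$ sets. Let $F$ be its nerve, with labels $\lambda(\alpha) \eqdef y'_{\mu_\alpha}$. A subordinate partition of unity gives a map $\varphi \colon \Pi_0 \to F$ such that $\nu \in O_\alpha$ for every vertex $\alpha$ of the carrier of $\varphi(\nu)$.

We claim that $F$ is thin. The sets $O_\alpha$ indexed by the vertices of a simplex have a common point $\nu$. If $n \leq e$, then $k_n+1$ labels of that simplex that were pairwise at $d_n$-distance more than $2$ would give $k_n+1$ disjoint balls, each of $\nu$-measure more than $1/k_n$. That is impossible. If $n>e$, then the simplex has at most $e+1 \leq k_n$ vertices anyway.

We also claim that:
\begin{equation}
\label{eq:close}
  \text{if } \nu \in O_\alpha \text{ and } \|\nu-\delta_y\| \leq 3\epsilon, \text{ then } d_0(y,\lambda(\alpha))<2.
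\end{equation}
Indeed, $\|\delta_y-\delta_{y_{\mu_\alpha}}\| < 7\epsilon$, so $d_0(y,y_{\mu_\alpha})<1$ by (\ref{eq:dirac}), while $d_0(y_{\mu_\alpha},\lambda(\alpha))<1$.

By (\ref{eq:close}), the labels of each simplex of $F$ have $d_0$-diameter less than $4$, hence $\varrho_1$-diameter at most $r_1$. By (c), $F$ has a $1$-realization $u$. By Theorem~\ref{thm:descent}, $b_1 \circ u \colon F \to X$ is negligible. It is therefore $R$-negligible for some $R$.

\emph{A cone that is too long.} We fix $n>R$. The space $P_n$ is finite-dimensional, so Lemma~\ref{lemma:approx} approximates the map $z \mapsto \delta_{i_n(z)}$ within $\epsilon$ by a map from $P_n$ to a polytope of $C$. That polytope is included in the set $S$ of probability measures on some finite subset of $Y$, and $S$ is a simplex because $\Phi$ is affine and injective. By assumption, $S$ has an $\epsilon$-displacement $\psi$ with $\dim \psi[S] \leq m$. By the choice of $\Pi$, the compactum $\psi[S]$ has an $\epsilon$-displacement with values in $\Pi$. Composing these three maps, we obtain a map $v \colon P_n \to \Pi$ such that:
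\[
  \|v(z)-\delta_{i_n(z)}\| < 3\epsilon \qquad \text{for every } z \in P_n.
\]
In particular, $v$ takes its values in $\Pi_0$. The map $w' \eqdef b_1 \circ u \circ \varphi \circ v$ is $R$-negligible, by Lemma~\ref{lemma:negl}, item~2.

Let $z \in P_n$, and let $\alpha$ be a vertex of the carrier of $\varphi(v(z))$. By (\ref{eq:close}), $d_0(i_n(z),\lambda(\alpha))<2$, so $\varrho_1(i_n(z),\lambda(\alpha)) \leq 1$. Since $u$ is a $1$-realization, $u(\varphi(v(z)))$ is within distance $2$ of $\pi_1(i_n(z))$. By (b), $\varrho_0(w'(z),w_n(z)) \leq 1$. By (a), $w'$ is near $w_n$. As $n>R$, this contradicts Proposition~\ref{prop:cone}.
\end{proof}

\begin{remark}
The inclusion of $L_p$ in $L_0$ is linear, injective and continuous. It restricts to an affine homeomorphism on the compact set $Q$, which is uniformly continuous in both directions. Hence Theorem~\ref{thm:main} also holds for $p=0$. It cannot hold for $p \geq 1$, by Schauder's argument.
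\end{remark}

\subsection{Weak admissibility}

A compact convex set $Q$ is \emph{weakly admissible} \cite{Nhu} if the following holds for every $\epsilon>0$. There are non-empty compact convex sets $Q_1,\ldots,Q_n$ with $Q=\conv(Q_1 \cup \cdots \cup Q_n)$, and maps $f_i \colon Q_i \to Q$ with finite-dimensional images, such that $\sum_i \|f_i(x_i)-x_i\|<\epsilon$ for all $x_i \in Q_i$. It is \emph{admissible} if one can always take $n=1$.

\begin{corollary}
The set $Q$ of Theorem~\ref{thm:main} is not weakly admissible. In particular, it is not admissible, and is not an absolute retract.
\end{corollary}
\begin{proof}
Let us assume that $Q$ is weakly admissible, and let $\epsilon$ be as in Theorem~\ref{thm:main}. We apply the definition with $\epsilon/2$, and then Lemma~\ref{lemma:approx} to the images of the maps $f_i$. This allows us to assume that each $f_i$ takes its values in a polytope $\Pi_i \subseteq Q$, and that $\sum_i \|f_i(x_i)-x_i\|<\epsilon$.

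Let $S \subseteq Q$ be a simplex. We write its vertices as convex combinations $v_j=\sum_i t_{ji}x_{ji}$ with $x_{ji} \in Q_i$. For $x=\sum_j s_jv_j$ in $S$, we let $t_i(x) \eqdef \sum_j s_jt_{ji}$. When $t_i(x)>0$, we also let $y_i(x) \eqdef \sum_j s_jt_{ji}x_{ji}/t_i(x)$, a point of $Q_i$. Summing over the indices $i$ such that $t_i(x)>0$, we have $x=\sum_i t_i(x)y_i(x)$, and we define $\psi(x) \eqdef \sum_i t_i(x)f_i(y_i(x))$. This is continuous, since each $\Pi_i$ is bounded, and it is an $\epsilon$-displacement of $S$. Its image lies in $\conv(\Pi_1 \cup \cdots \cup \Pi_n)$, whose dimension does not depend on $S$. This contradicts Theorem~\ref{thm:main}.

Finally, if $Q$ were an absolute retract, it would be a retract of the Hilbert cube. Its identity map would then be a uniform limit of maps that factor through finite-dimensional cubes, and $Q$ would be admissible by Lemma~\ref{lemma:approx}.
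\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams}
J.~F. Adams.
On the groups $J(X)$, IV.
\emph{Topology}, 5:21--71, 1966.

\bibitem{Atiyah61}
M.~F. Atiyah.
Characters and cohomology of finite groups.
\emph{Publ. Math. IH\'ES}, 9:23--64, 1961.

\bibitem{AtiyahK}
M.~F. Atiyah.
\emph{K-Theory}.
Benjamin, 1967.

\bibitem{CKR}
G.~Calinescu, H.~Karloff, and Y.~Rabani.
Approximation algorithms for the 0-extension problem.
\emph{SIAM J. Comput.}, 34:358--372, 2005.

\bibitem{Cauty94}
R.~Cauty.
Un espace m\'etrique lin\'eaire qui n'est pas un r\'etracte absolu.
\emph{Fund. Math.}, 146:85--99, 1994.

\bibitem{Cauty01}
R.~Cauty.
Solution du probl\`eme de point fixe de Schauder.
\emph{Fund. Math.}, 170:231--246, 2001.

\bibitem{Cauty05}
R.~Cauty.
R\'etractes absolus de voisinage alg\'ebriques.
\emph{Serdica Math. J.}, 31:309--354, 2005.

\bibitem{Cauty10}
R.~Cauty.
Points fixes des applications compactes dans les espaces ULC.
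arXiv:1010.2401, 2010.

\bibitem{Dob}
T.~Dobrowolski.
Revisiting Cauty's proof of the Schauder conjecture.
\emph{Abstr. Appl. Anal.}, 2003(7):407--433, 2003.

\bibitem{DSZ}
S.~Domoradzki, M.~Stawiska, and M.~Zarichnyi.
90+ years of the Scottish Book.
arXiv:2603.27867, 2026.

\bibitem{Dran}
A.~N. Dranishnikov.
On a problem of P.~S. Aleksandrov.
\emph{Mat. Sb.}, 135:551--557, 1988.

\bibitem{Hatcher}
A.~Hatcher.
\emph{Algebraic Topology}.
Cambridge University Press, 2002.

\bibitem{KPR}
N.~J. Kalton, N.~T. Peck, and J.~W. Roberts.
\emph{An $F$-Space Sampler}.
London Math. Soc. Lecture Note Series 89. Cambridge University Press, 1984.

\bibitem{Karoubi}
M.~Karoubi.
\emph{K-Theory: An Introduction}.
Springer, 1978.

\bibitem{Klee}
V.~Klee.
Leray--Schauder theory without local convexity.
\emph{Math. Ann.}, 141:286--296, 1960.

\bibitem{MNN}
A.~Mathew, N.~Naumann, and J.~Noel.
Derived induction and restriction theory.
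\emph{Geom. Topol.}, 23:541--636, 2019.

\bibitem{Nhu}
Nguyen To Nhu.
The fixed point property for weakly admissible compact convex sets: searching for a solution to Schauder's conjecture.
\emph{Topology Appl.}, 68:1--12, 1996.

\bibitem{NT}
Nguyen To Nhu and Le Hoang Tri.
No Roberts space is a counter-example to Schauder's conjecture.
\emph{Topology}, 33:371--378, 1994.

\bibitem{Roberts}
J.~W. Roberts.
A compact convex set with no extreme points.
\emph{Studia Math.}, 60:255--266, 1977.

\bibitem{Schauder}
J.~Schauder.
Der Fixpunktsatz in Funktionalr\"aumen.
\emph{Studia Math.}, 2:171--180, 1930.

\bibitem{Taylor}
J.~L. Taylor.
A counterexample in shape theory.
\emph{Bull. Amer. Math. Soc.}, 81:629--632, 1975.

\end{thebibliography}

\end{document}
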